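\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\begin{document}
\title[Free actions on $O(r)$ spheres]
{Solvable groups of rank $r$ act freely on a product of $O(r)$ spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Benson and Carlson conjectured that $r$ spheres suffice for a finite group of rank $r$ to act freely on a homotopy product of spheres. Jackson proved this for $\mathrm{Qd}(p)$-free groups of rank two. In this paper we treat all ranks, up to a constant factor. We show that every finite solvable group of rank $r$, and in particular every $p$-group for every prime $p$, acts freely and smoothly on a product of $O(r)$ spheres, with an absolute implied constant. The same holds for all finite groups whose composition factors of Lie type have bounded Lie rank.

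{\it 2020} MSC: 57S17, 55R25, 20D15, 20C15
\end{abstract}
\maketitle

\section{Introduction}
The rank $\rk(G)$ of a finite group $G$ is the largest $r$ such that $G$ contains $(\mathbb{Z}/p)^r$ for some prime $p$. The homotopy rank $\mathrm{h}(G)$ is the least $k$ for which there is a finite free $G$-CW complex homotopy equivalent to a product of $k$ spheres. The conjecture of Benson and Carlson \cite{bc} predicts that $\mathrm{h}(G)=\rk(G)$. Actions on $\rk(G)$ spheres were constructed by Swan \cite{sw} in rank one and by Adem and Smith \cite{as} for $p$-groups of rank two. Jackson \cite{j} constructed them for all rank two groups in which no $\mathrm{Qd}(p)$ with $p$ odd is $p'$-involved. Klaus \cite{kl} treated $p$-groups of rank three for odd $p$, and Yal\c{c}\i n \cite{y} obtained smooth actions of these groups. See \cite{hy} for a recent survey.

For general groups, \"Unl\"u and Yal\c{c}\i n \cite{uy} bounded $\mathrm{h}(G)$ in terms of the fixity of a faithful representation, a number that is not controlled by the rank. Davis \cite{d} showed that one more sphere gives a smooth action. Here we prove a bound that is linear in the rank and needs no hypothesis on $\mathrm{Qd}(p)$. Its statement requires one definition.

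\begin{definition}
Let $d(G)$ be the least integer $d\geq1$ such that every composition factor of $G$ of Lie type comes from an algebraic group of rank at most $d$.
\end{definition}

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa$ such that every nontrivial finite group $G$ acts freely and smoothly on a product of at most $\kappa\, d(G)^2\rk(G)$ spheres. In particular $\mathrm{h}(G)\leq\kappa\, d(G)^2\rk(G)$.
\end{theorem}

\begin{corollary}
A finite solvable group of rank $r\geq1$ acts freely and smoothly on a product of at most $\kappa r$ spheres. This includes all groups of odd order and all $p$-groups, for every prime $p$.
\end{corollary}

Our constant is very large, so we do not obtain the conjectured value $\kappa=1$, nor Jackson's exact count in rank two. We have also been unable to remove the factor $d(G)^2$ (see Remark \ref{rem:gap}).

Most of the work goes into a statement about $p$-groups. We say that a group has \emph{length at most $c$} on a module if every product $(g_1-1)\cdots(g_c-1)$ acts as zero. Throughout, $O(\cdot)$ hides an absolute constant, independent of $p$, unless a subscript says otherwise.

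\begin{theorem}\label{thm:p}
Let $P$ be a finite $p$-group of rank at most $r$ and $V$ an elementary abelian normal subgroup. Then $P$ has a subgroup of index $p^{O(r)}$ that has length at most $8$ on $V$.
\end{theorem}

Sections \ref{sec:pre} and \ref{sec:suf} reduce Theorem \ref{thm:main} to finding a suitable normal series for each prime. Sections \ref{sec:lie}--\ref{sec:p} prove Theorem \ref{thm:p}, and Section \ref{sec:fin} constructs the series.

\section{Preliminaries}\label{sec:pre}
We start with an iterated form of the $p$-effective characters of \cite{j}.

\begin{definition}\label{def:seq}
Let $\chi_1,\dots,\chi_k$ be class functions on the $p$-elements of $G$ with $\chi_i(1)>0$. Let $\mathcal F_0$ be the family of all $p$-subgroups, and let
\[\mathcal F_i=\{H\in\mathcal F_{i-1}:[\chi_i|_H,1_H]\neq0\}.\]
We call $\chi_1,\dots,\chi_k$ a \emph{$p$-effective sequence} if each $\chi_i$ restricts to a character of every member of $\mathcal F_{i-1}$ and $\mathcal F_k=\{1\}$.
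\end{definition}

We use the following known results.

\begin{theorem}[{Klaus \cite{kl}; see also \cite{uy}}]\label{thm:kl}
Let $X$ be a finite dimensional $G$-CW complex. Let $\chi$ be a class function, defined on the union of the isotropy subgroups, that restricts to a character of each of them. For some $n\geq1$ there is a $G$-spherical fibration over $X$ whose fiber over $x$ is $G_x$-homotopy equivalent to the unit sphere of the representation with character $n\chi|_{G_x}$. Its total space is $G$-homotopy equivalent to a finite dimensional $G$-CW complex.
\end{theorem}

\begin{theorem}[{Davis \cite[Theorem 1]{d}}]\label{thm:d}
If $G$ acts freely on a finite CW-complex homotopy equivalent to a product of $k$ simply connected spheres, then $G$ acts freely and smoothly on a product of $k+1$ spheres.
\end{theorem}

\begin{lemma}[{see \cite{ln}}]\label{lem:contr}
Every finite group $G$ acts on a finite dimensional contractible complex with isotropy subgroups of prime power order.
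\end{lemma}

\begin{proof}
Suppose that $H\subseteq G$ is not of prime power order, and consider the unit sphere of its reduced complex regular representation. It has no fixed point, and each Sylow subgroup $P$ of $H$ occurs as an isotropy group. Modifying the identity map near such an orbit changes its degree by any multiple of $[H:P]$. Hence there is an equivariant self-map of degree zero. Its mapping telescope is contractible and has no fixed point. Coinduce these telescopes to $G$ and take their product.
\end{proof}

\begin{theorem}\label{thm:top}
If $G$ has a $p$-effective sequence of length at most $k$ for every prime $p$ dividing $|G|$, then $G$ acts freely and smoothly on a product of $k+2$ spheres.
\end{theorem}

\begin{proof}
Pad the sequences to length $k$ and multiply their $i$-th terms by positive integers so that they agree at $1$. They then combine into a class function $\chi_i$ on the elements of prime power order. Let $X_0$ be given by Lemma \ref{lem:contr}. Suppose that $X_{i-1}$ is finite dimensional, is homotopy equivalent to a product of $i-1$ spheres, and has its isotropy in the families $\mathcal F_{i-1}$. Apply Theorem \ref{thm:kl} to $\chi_i$. The stable spherical fibrations over a finite complex form a finite group, so after taking a fiber join we may assume that the underlying fibration is trivial with simply connected fiber. The total space $X_i$ has its isotropy in the families $\mathcal F_i$.

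Thus $X_k$ is free, and $X_k/G$ is finitely dominated \cite{wa}. Its product with $\mathbb S^3$ has the homotopy type of a finite complex \cite{ge}. Now apply Theorem \ref{thm:d}.
\end{proof}

\section{A sufficient condition for $p$-effective sequences}\label{sec:suf}
Fix a prime $p$ and let $M\subseteq N$ be normal subgroups of $G$. We say that $N/M$ has \emph{cost at most $k$} if at most $k$ steps as in Definition \ref{def:seq} lead from the family of $p$-subgroups $H$ with $H\cap M=1$ to the family of those with $H\cap N=1$. Costs add along a normal series. If $G/1$ has cost at most $k$, then $G$ has a $p$-effective sequence of length at most $k$.

\begin{proposition}\label{prop:cost}
The section $N/M$ has cost at most $k$ in each of these cases:
\begin{enumerate}
\item $|N/M|_p\leq p^k$;
\item the solutions of $x^p=1$ in $N/M$ form an abelian subgroup, and $k=\rk(G)$;
\item there is a $G$-invariant function $\theta$ on the $p$-elements of $N/M$, with $\theta(1)=k$, whose restriction to each $p$-subgroup $H\neq1$ is a nonnegative rational combination of characters with $[\theta|_H,1_H]\in\{0,\dots,k-1\}$.
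\end{enumerate}
\end{proposition}

\begin{proof}
Denominators can be cleared, so rational combinations of characters suffice. Take a $G$-invariant function $\varphi$ on the $p$-elements of $N$ and extend it by zero. Its restriction to $H$ is $[H:H\cap N]^{-1}\mathrm{Ind}_{H\cap N}^H\varphi$. We therefore need only consider $H\cap N$, which embeds in $N/M$.

In case (1), let $\delta$ be the indicator function of the identity and use $\varphi=p^j\delta-1$ for $j=k,\dots,1$. This is a character of any group of order dividing $p^j$, and it has no trivial constituent exactly when the order is $p^j$. In case (2), replace $N$ by the preimage of the given abelian subgroup, which does not change the target family. Then $|H\cap N|\leq p^k$, and the same functions work. In case (3), use $\varphi=\theta-j$ for $j=0,\dots,k-1$.
\end{proof}

\section{Graded Lie algebras}\label{sec:lie}
In this section all vector spaces are finite dimensional over $\kk=\overline{\F}_p$, and gradings are by real numbers. We write $W_I$ for the part of $W$ with degrees in $I$, and similarly $W_{\geq t}$ and $W_{>t}$. The \emph{order} $\ord v$ is the lowest degree occurring in $v$. For a subspace $S$, the span $\gr S$ of the lowest terms of its elements has the same dimension as $S$.

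Let $L$ be a Lie algebra graded by positive reals, regarded as a module over itself. Elements of $Y=L_{(0,1]}$ are \emph{letters}. A \emph{word} $B=y_k\cdots y_1$ acts on any $L$-module, with $y_1$ acting first. Codimensions are taken in $Y$.

Our first lemma turns words into commutators. It uses the maximal rank argument familiar from \cite{fl}.

\begin{lemma}\label{lem:gen}
Let $W$ be a graded $L$-module, and let $E\subseteq W_{\geq s}$ and $S\subseteq Y$ be subspaces. There is $e\in E$ such that $K=\{y\in Y:ye\in W_{>s+4}\}$ has codimension at most $\dim W_{[s,s+4]}$ and has the following property. For $y\in K$ and $v\in E$ there is a letter $y^+$, with $\ord y^+\geq\ord y$ and with $y^+\in S$ if $y\in S$, such that
\[z_k\cdots z_2\,y\,v\equiv[z_k,\dots,[z_2,y^+]\dots]\,e\pmod{W_{>s+T+3}}\]
for all Lie monomials $z_i$ in letters of $K$. Here $T$ is the sum of the orders of $y$ and of the letters of the $z_i$.
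\end{lemma}

\begin{proof}
Work first modulo $W_{>s+4}$. Choose $e$ so that $y\mapsto ye$ has the largest possible rank on each of the finitely many spaces $Y_{\geq t}$ and $S\cap Y_{\geq t}$. Let $y\in K$ lie in such a space. If $yv$ were outside the image of that space, then $e+\varepsilon v$ would give a larger rank for almost all $\varepsilon\in\kk$. So $yv\equiv y^+e$ for some $y^+$ as stated. Expanding the commutator gives $z_k\cdots z_2y^+e$, plus products in which a letter of $K$ acts directly on $e$. Since nonzero letters have order at most $1$, all the errors lie in $W_{>s+T+3}$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $W$ be a graded $L$-module, let $a>0$, and put $I=[t,t+2]$ and $I'=[t+a+1,t+a+3]$. There is a graded subspace $S\subseteq Y$ with
\[\codim S\leq\min(\dim W_I,\dim W_{I'})+\dim L_{[a,a+3]}\]
such that no word in homogeneous letters of $S$ takes a homogeneous vector of degree at most $t$ to a nonzero vector of degree at least $t+a+3$.
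\end{lemma}

\begin{proof}
For a graded subspace $S$, let $\mathfrak s$ be the Lie algebra it generates. Let $H=H(S)$ be the $\mathfrak s$-module generated by $W_{\leq t}$, modulo its largest graded submodule that vanishes in degrees at least $t+a+3$. We want $H(S)=0$. Put $h(S)=\min(\dim H_I,\dim H_{I'})$. We claim that if $H\neq0$, there is a proper graded subspace $S'\subset S$ with
\begin{equation}\label{eq:cut}
\dim S/S'\leq h(S),\qquad h(S')\leq\dim\mathfrak s_{[a,a+3]}-\dim\mathfrak s'_{[a,a+3]}.
\end{equation}
Starting at $S=Y$ and summing these inequalities proves the lemma.

Dualizing $W$ and reflecting degrees exchanges $I$ with $I'$ and dualizes every $H(S)$. So we may assume $h(S)=\dim H_I$. Choose $e\in H_{[t,t+1]}$ so that $y\mapsto ye\in H$ has maximal rank on each $S_{\geq c}$. Let $K$ be the annihilator of $e$ in $S$, and let $S'=\gr K$. Letters raise degrees by at most $1$, so $SH_{[t,t+1]}\neq0$ and $S'$ is proper. The first inequality holds because $Se\subseteq H_I$.

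In each degree of $I'$, the module $H(S')$ is a quotient of the span in $H$ of vectors $y_k\cdots y_1v$. Here $k\geq1$, and $y_i\in S'$ and $v\in H_{[t,t+1]}$ are homogeneous. Lift the $y_i$ to $K$. As in Lemma \ref{lem:gen}, but now with no error terms, the lifted vector lies in $\mathfrak s_{\geq a}e$. Hence the map $\mathfrak s_{\geq a}\to H/H_{>t+a+3}$, $x\mapsto xe$, has rank at least $\dim H(S')_{I'}\geq h(S')$. This map kills $\mathfrak s_{>a+3}$. It also kills the Lie monomials in $K$ of order at least $a$, and their lowest terms span a space containing $\mathfrak s'_{\geq a}$. This gives the second inequality in \eqref{eq:cut}.
\end{proof}

A \emph{weight} of an element $x\in L$ is a chosen lower bound for $\ord x$. A weight of a word is a chosen lower bound for the sum of the orders of its letters. Consider an expression such as $CBAx$, where $A,B,C$ are words, and let $T$ be the sum of all the weights in it. We call it \emph{$\sigma$-tight} if its value is not in $L_{>T+\sigma}$. The next lemma moves $A$ past $B$, so that it can be joined to the first letters of $C$.

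\begin{lemma}\label{lem:rot}
Let $S\subseteq Y$ be a subspace, let $q\geq2$, and let $\mathcal T,\mathcal B$ be finite sets of positive multiples of $1/q$. There is a subspace $K\subseteq Y$ with
\[\codim K\leq\sum_{\tau\in\mathcal T}\ \sum_{\beta\in\mathcal B\cup\{0\}}\dim L_{[\tau+\beta,\,\tau+\beta+4]}\]
and the following property. Let $CBAx$ be $\sigma$-tight with $\sigma\leq2$, where $A$ is a word in $S\cap K$, the words $B$ and $C$ are in $K$, and $B$ is nonempty. Suppose that the weights of $x$ and $A$, rounded down to multiples of $1/q$, are $\tau\in\mathcal T$ and $\beta\in\mathcal B$; we also allow $A$ to be empty with $\beta=0$. Then there is a $(\sigma+2/q)$-tight expression $CA'b$, where $b\in L$ has the weight of $B$, and $A'$ is a word in $S$ of weight $\beta$ that is empty if $A$ is.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:gen} to $E=L_{\geq\tau}$ and $S$, for each $\tau$. This gives vectors $e_\tau$ and subspaces whose intersection we call $K^*$. Let $E_{\tau,\beta}\subseteq L_{\geq\tau+\beta}$ be spanned by all $A''z$, where $z\in L_{\geq\tau}$ and $A''$ is a word in $S\cap K^*$ of weight $\beta$. Apply the lemma again to each $E_{\tau,\beta}$, with $K^*$ in place of $S$. Let $K$ be the intersection of all the subspaces obtained.

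Let $T$ be the total weight of $CBAx$. Rounding loses at most $1$, so the congruences below hold modulo $L_{>T+2}$. If $A$ is empty, Lemma \ref{lem:gen} gives $CBx\equiv[Cb,e_\tau]$, where $b$ is the commutator formed from $B$. So $Cb\notin L_{>T+\sigma-\tau}$, as required.

Otherwise $Ax\in E_{\tau,\beta}$. The second application gives $CBAx\equiv C[b,e]$, where $e\in E_{\tau,\beta}$ and $b$ is a Lie monomial in letters of $K^*$ having the weight of $B$. Hence $C[b,A''z]\notin L_{>T+\sigma}$ for some spanning vector $A''z$. Write $A''=y_k\cdots y_1$. The first application now gives
\[C[b,A''z]\equiv\big[\,C[b,v],\,e_\tau\big],\qquad v=[y_k,\dots,[y_2,y_1^+]\dots],\]
with $y_1^+\in S$. Thus $C[b,v]\notin L_{>T+\sigma-\tau}$. Finally, $[b,v]=-\mathrm{ad}(v)b$ is a signed sum of terms $A'b$, where $A'$ is a rearrangement of $y_k\cdots y_2y_1^+$. One of these terms is as required.
\end{proof}

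\section{Linear $p$-groups}\label{sec:lin}
Write $\nm P=\log_p|P|$. In this section we bound the order of a $p$-subgroup of $GL_n(\F_p)$ in terms of its invariant filtrations. The problem is related to Pyber's question on large abelian sections (see \cite{sa}).

A \emph{filtration} $(V_{\geq t})$ of a finite vector space is obtained by assigning real weights to a basis. For an endomorphism $f$, let $\lambda(f)$ be the largest $t$ such that $fV_{\geq s}\subseteq V_{\geq s+t}$ for all $s$. Any two filtrations arise from a common basis, so we can form their convex combinations, and $\lambda(f)$ is a concave function of the filtration. We use the following principle, which goes back to Kempf \cite{ke}.

\begin{lemma}\label{lem:fix}
A nonempty compact convex set of filtrations has a member fixed by every semilinear automorphism that preserves the set. The same holds for tuples of filtrations of several spaces.
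\end{lemma}

\begin{proof}
The sum of the squares of the weights is strictly convex, so it has a unique minimizer.
\end{proof}

Let $V=\F_p^n$ and let $P\subseteq GL(V)$ be a $p$-group. A $P$-invariant filtration gives normal subgroups $P_{\geq t}=\{g:\lambda(g-1)\geq t\}$ with $[P_{\geq s},P_{\geq t}]\subseteq P_{\geq s+t}$.

\begin{definition}
The \emph{score} of a $P$-invariant filtration is $\int_0^1\nm{P_{\geq t}}\,dt$. Let $D(M)=D_P(M)$ be the largest score of one with weights in $[0,M]$, and call a filtration attaining it \emph{$M$-optimal}. Put $\Theta(P)=D(1)$ and $u(M)=MD'(M)$, where $D'$ is the left derivative.
\end{definition}

For weights in $[0,M]$, the group $P_{\geq t}$ has length at most $M/t+1$.

\begin{lemma}\label{lem:D}
\begin{enumerate}
\item $D$ is concave and nondecreasing, with $D(0)=0$. Some $M$-optimal filtration is invariant under the normalizer of $P$.
\item If $S\subseteq P$, then $D_S\leq D_P$. If $S$ has length at most $M+1$, then $\nm S\leq D_P(M)$.
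\item For $M\geq1$ there is $N\lhd P$ with $D(M)-u(M)\leq\nm N\leq D(M)$ such that $P/N$ has a faithful module of dimension $n$ with $\Theta(P/N)\leq3u(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two filtrations give two normal series $P_{\geq s}$ and $P'_{\geq t}$. Their Schreier refinements have the same factors, indexed by pairs $(s,t)$. The factor $(s,t)$ is covered by $P_{\geq s}\cap P'_{\geq t}$, and on this subgroup a convex combination of the filtrations has $\lambda\geq(1-\theta)s+\theta t$. So the score is concave, and hence so is $D$. Lemma \ref{lem:fix} gives the invariance.

(2) Part (1) gives $D_S\leq D_{N_P(S)}$, and iterated normalizers reach $P$. For the second claim, filter $V$ by the powers of the augmentation ideal of $S$, with weights $0,1,2,\dots$.

(3) Take an $M$-optimal filtration, and let $N$ be the kernel of the action on $\bigoplus_iV_{\geq i}/V_{\geq i+1}$, summed over the integers $0\leq i\leq M$. Then $P_{\geq1}\subseteq N$, and $\nm N\leq D(M)$ by (2). For small $\theta$, multiplying all weights by $1+\theta$ raises the score by $\theta(D(M)-\nm{P_{\geq1}})$. By concavity $D(M)-\nm{P_{\geq1}}\leq u(M)$.

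Now restrict a $1$-optimal filtration for $P/N$ to each summand, add $2i$ to the weights on the $i$-th summand, and lift the result to $V$. This gives
\[\nm N+\Theta(P/N)\leq D(3M)\leq D(M)+2u(M).\qedhere\]
\end{proof}

The next two lemmas treat elements $x$ for which $x-1$ has large and small rank, respectively.

\begin{lemma}\label{lem:high}
Let $x\in P$ and $S=C_P(x)$. There is $N\lhd S$ such that $S/N$ has a faithful module of dimension at most $n-\frac14\rank(x-1)$ with $\nm N+\Theta(S/N)\leq6\Theta(P)$.
\end{lemma}

\begin{proof}
Put $\xi=x-1$ and
\[V_1=\sum_k\im\xi^k\cap\ker\xi^k,\qquad V_2=\sum_k\im\xi^{3k}\cap\ker\xi^k,\qquad W=V/V_1\oplus V_2.\]
In a Jordan block of size $a+b$ with generator $w$, say that $\xi^aw$ has type $(a,b)$. Then $V_1$ is spanned by the types with $a\geq b$, and $V_2$ by those with $a\geq3b$. A block of size $l$ contributes $\lfloor l/2\rfloor-\lfloor l/4\rfloor\geq(l-1)/4$ to $\dim V_1/V_2$. So $\dim W\leq n-\frac14\rank\xi$.

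Let $\mathcal A$ be the algebra of endomorphisms commuting with $\xi$, and let $\mathcal I$ be the annihilator of $W$ in $\mathcal A$. Let $f\in\mathcal I$ and let $\xi^aw\in V_1$ have type $(a,b)$. Then $fw\in V_1\cap\ker\xi^{a+b}$, so it involves only types $(a',b')$ with $a'\geq b'$ and $b'\leq2a$. As $a'+a\geq3(b'-a)$, we get $f\xi^aw\in V_2$. Hence $\mathcal I^3=0$.

Let $N$ be the kernel of $S$ on $W$, and compute $\lambda$ from a $1$-optimal filtration of $W$. Let $V_{\geq t}$ be the sum of the spaces $f_1\cdots f_kV$ with $f_i\in\mathcal A$, $\lambda(f_i)\geq0$ and $\sum\min(\lambda(f_i),1)\geq t$. If $t>6$, such a product splits into three factors with $\lambda>1$, and each of these lies in $\mathcal I$. So this $S$-invariant filtration has weights in $[0,6]$. Its score is at least $\nm N+\Theta(S/N)$, and $D_S(6)\leq6\Theta(P)$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $X\lhd P$, and suppose that $\rank(x-1)\leq\rho$ for all $x\in X$. There are $P$-submodules $U\subseteq U'$ with $[U',X]\subseteq U$ and $\dim U+\dim V/U'\leq4\rho$.
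\end{lemma}

\begin{proof}
For a subquotient $W$, let $e(W)$ be the average rank of $x-1$ on $W$, over $x\in X$. If $X$ acts nontrivially, choose $z\in X$ that acts nontrivially and commutes with $P$ on $W$. Let $k$ be the rank of $\zeta=z-1$ on $W$, and put $W'=\ker\zeta/(\ker\zeta\cap\im\zeta)$. Then $\dim W-\dim W'\leq2k$.

The maps $x-1$ and $x-z$ induce the same map $\ker\zeta\to W/\im\zeta$. Its rank $b$ is the rank of $x-1$ on $W'$. The Schur complements of a common invertible $b\times b$ minor differ by a matrix of rank $k$, so
\[\rank(x-1)+\rank(z^{-1}x-1)\geq2b+k.\]
Averaging gives $e(W)\geq e(W')+k/2$. Start at $V$ and repeat until $X$ acts trivially.
\end{proof}

Now fix an $M$-optimal filtration. The lowest terms of the maps $g-1$ make $\gr V=\kk\otimes\bigoplus V_{\geq s}/V_{>s}$ a graded module for the Lie algebra
\[L=\kk\otimes\bigoplus_{t>0}P_{\geq t}/P_{>t}.\]
A \emph{penalty} $c$ consists of a nonnegative function on each $L_t$, $0<t\leq1$, whose sublevel sets are subspaces. Let $|c|$ be the sum of its values over bases adapted to these subspaces.

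\begin{lemma}\label{lem:path}
Suppose that $u(M)>0$. For every penalty $c$ there is a word $y_k\cdots y_1$ in homogeneous letters, of total degree $M$, that is nonzero on $(\gr V)_0$ and satisfies $\sum c(y_i)\leq M|c|/u(M)$.
\end{lemma}

\begin{proof}
Otherwise all such nonzero words have penalty at least $T$, for some $T>M|c|/u(M)$. For homogeneous $v$, let $\delta(v)$ be the least $t$ such that $v$ is in the span of the images of $(\gr V)_0$ under words of penalty at most $t$. Give $v$ the new weight $-\min(\delta(v),T)$. This filters each graded piece, with weights in $[-T,0]$ that equal $0$ in degree $0$ and $-T$ in degree $M$. The corresponding function $\lambda'$ satisfies $\lambda'(y)\geq-c(y)$. Hence the sum of $\min(\lambda',0)$ over a homogeneous basis of $Y$ adapted to $\lambda'$ is at least $-|c|$.

These filtrations are defined over a finite field. Over that field, the tuples of filtrations satisfying the stated conditions on the weights and on this sum form a compact convex set. It is preserved by $P$ and by the Galois group. By Lemma \ref{lem:fix} it has a $P$-invariant member defined over $\F_p$. Use that member to refine the filtration of $V$, adding $\theta$ times the new weights to the old ones. For small $\theta>0$ the weights lie in $[0,M-\theta T]$ and the score is at least $D(M)-\theta|c|$. This contradicts $D(M-\theta T)\leq D(M)-\theta Tu(M)/M$.
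\end{proof}

We come to the main step. Lemma \ref{lem:cut} gives a subspace $S$ that admits no long tight word. Lemma \ref{lem:path} gives a tight word with many short runs of letters from $S$, and Lemma \ref{lem:rot} joins these runs into a long one.

\begin{proposition}\label{prop:key}
There is an absolute constant $\Lambda_0\geq1$ with the following property. Let $P\neq1$, $\Lambda\geq\Lambda_0$ and $M\geq e^\Lambda$. Suppose that $u(M)\geq D(M)/(2\Lambda)$ and that $D(ZM)\leq\sqrt Z\,D(M)$ for all $Z\geq1$. Then some $x\in P$ satisfies
\[[P:C_P(x)]\leq p^{\Lambda^2D(M)}\quad\text{and}\quad\rank(x-1)\geq e^{-\Lambda}D(M).\]
\end{proposition}

\begin{proof}
Write $D=D(M)$ and $u=u(M)$, so that $\dim L_{\geq1}\leq D\leq2\Lambda u$. Fix $m=10^5$ and $q=2m$. We take $\Lambda$ large, and $o(\cdot)$ refers to $\Lambda\to\infty$, uniformly in all other data.

\emph{Step 1: choice of degrees.} Over the integers $a\in[e^{\Lambda/4},e^{\Lambda/2}]$ we have $\sum\dim L_{[a,a+3]}\leq8\Lambda u$ and $\sum1/a\geq\Lambda/5$. So we can fix such an $a$ with $\dim L_{[a,a+3]}\leq40u/a$. Put
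\[\alpha=\lceil3a/m\rceil,\qquad J_i=\Lambda^{2(m+2-i)}a\quad(1\leq i\leq m+2).\]
Note that $J_1=o(M)$. Let $\Omega$ be the set of multiples of $1/q$ within distance $2m$ of one of $0,\alpha,\dots,m\alpha$. Its size is bounded. By averaging, for $1\leq i\leq m+1$ there is an integer $j_i\in[J_i,2J_i]$ with
\begin{equation}\label{eq:thin}
\sum_{\omega,\omega'\in\Omega}\dim L_{[j_i+\omega+\omega',\ j_i+\omega+\omega'+4]}=O(D/J_i)=o(u/J_{i+1}).
\end{equation}

\emph{Step 2: choice of subspaces.} Put $j=j_{m+1}$. Lemma \ref{lem:cut}, with $W=L$ and $t=j+4$, gives a graded subspace $S$ of codimension at most $(40+o(1))u/a$. We claim:
\begin{equation}\label{eq:no}
\parbox{0.8\textwidth}{if $b\in L$ has weight in $[j,j+1]$ and $A$ is a word in $S$ of weight $\beta\geq a+7$, then $Ab$ is not $2$-tight.}
\end{equation}
Indeed, let $A_0$ be the shortest initial part of $A$ whose orders sum to at least $a+7$. A component of $A_0b$ of degree at most $j+a+11$ comes from components of $b$ of degree at most $t$, and it has degree at least $t+a+3$. So it vanishes. The remaining letters add at least $\beta-a-8$, whence $Ab\in L_{>j+\beta+3}$. This proves \eqref{eq:no}.

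Put $S_{m+1}=S$. For $i=m,\dots,1$, apply Lemma \ref{lem:rot} to $S_{i+1}$ with $\mathcal T=j_i+\Omega$ and $\mathcal B=\Omega\cap(0,\infty)$. Call the resulting subspace $K_i$, and put $S_i=S_{i+1}\cap K_i$. By \eqref{eq:thin}, $\codim K_i=o(u/J_{i+1})$.

Let $\eta=\Lambda^{-4}$ and $X=P_{\geq\eta}$. Dividing all weights on $V$ by $\eta$ gives
\begin{equation}\label{eq:tiny}
\nm X+\eta^{-1}\sum_{t<\eta}t\dim L_t\leq D(M/\eta)\leq\Lambda^2D.
\end{equation}
So every $x\in X$ satisfies the required bound on $[P:C_P(x)]$. Suppose that they all have $\rank(x-1)<e^{-\Lambda}D$. Take $U\subseteq U'$ from Lemma \ref{lem:low}, and put $W=\gr U\oplus(\gr V/\gr U')$. Apply Lemma \ref{lem:gen} to $E=W_{\geq s}$ for every integer $s$, and let $K_0$ be the intersection of the resulting subspaces. Then $\codim K_0\leq5\dim W\leq20e^{-\Lambda}D=o(u/J_1)$.

\emph{Step 3: choice of a word.} Put $K_i'=K_0\cap\dots\cap K_i$ and $S'=S\cap K_m'$. For a nonzero homogeneous letter $y$ define
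\[c(y)=\sum_{i=0}^m5J_{i+1}\mathbf 1_{y\notin\gr K_i'}+\alpha\,\mathbf 1_{y\notin\gr S'}+\deg(y)\,\mathbf 1_{\deg y<\eta}.\]
The subspaces are nested, so $c$ is a penalty. Step 2 and \eqref{eq:tiny} give $|c|\leq(120/m+o(1))u<u/100$. By Lemma \ref{lem:path} there is a word of penalty at most $M/100$ that leads through nonzero vectors of $\gr V$ from degree $0$ to degree $M$. Its letters of degree less than $\eta$ have total degree at most $M/100$, and all other letters map $\gr U'$ into $\gr U$. Hence either the vectors outside $\gr U'$ or the vectors inside $\gr U$ cover an interval of degrees of length at least $M/3$. We regard that part of the word as acting on $W$.

Choose a uniformly random point in the first $M/4$ of this interval. From it, lay out consecutive half-open intervals of lengths
\[j_1,\ \alpha,\ j_2,\ \alpha,\ \dots,\ j_m,\ \alpha,\ j_{m+1}+1.\]
Sort the letters by the degree of the vector on which they act. This gives words $B_1,R_1,\dots,B_m,R_m,B_{m+1}$. We take their total degrees as their weights; these are within $1$ of the lengths above.

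Call $R_i$ \emph{good} if all its letters lie in $\gr S'$, and \emph{bad} otherwise. A \emph{violation} is a letter following $B_i$ that is not in $\gr K_i'$, where $0\leq i\leq m$ and all the letters of these words count as following $B_0$. The intervals following $B_i$ have total length at most $5J_{i+1}$, and a given letter falls in a given interval of length $h$ with probability at most $4h/M$. So the expected value of
\[\#\{\text{violations}\}+\tfrac1m\#\{i:R_i\text{ is bad}\}\]
is at most $(4/M)(M/100)<1/2$. Fix a position with no violations and at least $m/2$ good words $R_i$.

Replace each letter by one with the same lowest term, so that the letters following $B_i$ lie in $K_i'$ and those of each good $R_i$ lie in $S'$. Absorb each bad $R_i$ into $B_{i+1}$, leaving $R_i$ empty. Delete letters from the end of $B_{m+1}$ until its weight lies in $[j,j+1]$.

\emph{Step 4: joining the runs.} Let $T$ be the total weight of the resulting word. It acts on a vector of $W$ with degree in $[s,s+1)$ for some integer $s$, and the value is not in $W_{>s+T+1}$. By the choice of $K_0$, Lemma \ref{lem:gen} gives a $1$-tight expression
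\[B_{m+1}R_m\cdots B_2R_1\,x_1\]
in $L$, where $x_1$ is the commutator formed from $B_1$.

Suppose inductively that $B_{m+1}R_m\cdots B_{i+1}R_iA_ix_i$ is $(1+\frac{i-1}m)$-tight, where $x_i$ has the weight of $B_i$, the word $A_i$ is in $S_i$, and $A_1$ is empty. Apply Lemma \ref{lem:rot} with $A=R_iA_i$ and $B=B_{i+1}$. The weight of $x_i$ is within $2$ of $j_i$ or $j_i+\alpha$. The weight of $A$ is within $m+1$ of $\alpha$ times the number of good words so far. So the hypotheses hold, and we obtain the same statement for $i+1$.

We end with a $2$-tight expression $A_{m+1}x_{m+1}$. Here $x_{m+1}$ has weight in $[j,j+1]$, and $A_{m+1}$ is a word in $S$ of weight at least $m\alpha/2-m-1\geq a+7$. This contradicts \eqref{eq:no}.
\end{proof}

\begin{theorem}\label{thm:lin}
Every $p$-subgroup $P\subseteq GL_n(\F_p)$ satisfies $\nm P=O(\Theta(P)+n)$.
\end{theorem}

\begin{proof}
Put $\Lambda_1=9e^{2\Lambda_0}$, $\kappa_1=2e^{\Lambda_1}$ and $\kappa_2=4e^{\Lambda_1}(\Lambda_1^2+6+6\kappa_1)$. We prove $\nm P\leq\kappa_1\Theta+\kappa_2n$, where $\Theta=\Theta(P)$, by induction on $\nm P+n$. We may assume $P\neq1$, so that $\Theta>0$.

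Suppose first that $u(M)<D(M)/(2\ln M)$ throughout $[e^{\Lambda_0},e^{\Lambda_1}]$. Integrating gives $D(e^{\Lambda_1})\leq\sqrt{\Lambda_1}\,D(e^{\Lambda_0})\leq\sqrt{\Lambda_1}\,e^{\Lambda_0}\Theta$. Hence $u(e^{\Lambda_1})\leq\Theta/6$. Lemma \ref{lem:D}(3) gives $N\neq1$ with $\nm N\leq e^{\Lambda_1}\Theta$ and $\Theta(P/N)\leq\Theta/2$, and induction completes this case.

Otherwise $u(e^\Lambda)\geq D(e^\Lambda)/(2\Lambda)$ for some $\Lambda\in[\Lambda_0,\Lambda_1]$. Choose $M\geq e^\Lambda$ maximizing $D(M)/\sqrt M$. If $M>e^\Lambda$, then $u(M)\geq D(M)/2$. So Proposition \ref{prop:key} applies in any case. By Lemma \ref{lem:high} and induction,
\[\nm P\leq\Lambda_1^2D(M)+6\Theta+6\kappa_1\Theta+\kappa_2\big(n-\tfrac14e^{-\Lambda_1}D(M)\big).\]
Since $\Theta\leq D(M)$, the right side is at most $\kappa_2n$.
\end{proof}

\section{$p$-groups of rank $r$}\label{sec:p}
We now bring in the rank. Before proving Theorem \ref{thm:p} we need two lemmas. The first is due to Thompson and Blackburn for odd $p$ \cite[III.12]{hu}; see \cite{ma} for $p=2$. Put $\hat p=p$ for odd $p$ and $\hat p=4$ for $p=2$.

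\begin{lemma}\label{lem:alp}
Let $E$ be maximal among the abelian normal subgroups of $P$ of exponent dividing $\hat p$. Then every subgroup $H$ of $C_P(E)$ is generated by $\rk(P)$ elements.
\end{lemma}

\begin{proof}
Alperin's theorem \cite[III.12.1]{hu} states that all elements of $C_P(E)$ of order dividing $\hat p$ lie in $E$. So the elements of $H$ of order dividing $\hat p$ are central. We show by induction that any group $H$ with this property is generated by $\nm Z$ elements, where $Z=\Omega_1(H)$.

Let $B/Z$ be maximal abelian normal of exponent dividing $\hat p$ in $H/Z$. The $\hat p$-th power map is a homomorphism $B\to Z$. For $b\in B$ and $g\in H$, the commutator $[b,g]$ lies in its kernel and so is central. As $b^p$ is central, $[b,g]\in Z$. By Alperin's theorem, $H/Z$ inherits the property. The $p$-th power map embeds $\Omega_1(H/Z)$ in $Z\cap\Phi(H)$, so $H/Z$ is generated by $\nm{Z\cap\Phi(H)}$ elements. The claim follows.
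\end{proof}

\begin{lemma}\label{lem:class}
Let $\Gamma$ be a $p$-group of class at most $c$ with $\Gamma/Z(\Gamma)$ of exponent at most $p^c$. Let $W$ be an abelian normal subgroup and let $c_0\geq8$. Suppose that whenever $W\subseteq\Gamma_1\subseteq\Gamma$ and $\Gamma_1$ has class $l>c_0$, the groups $\gamma_k(\Gamma_1)$ with $k\geq l-4$ are generated by $s$ elements. Then $W$ lies in a subgroup of class at most $c_0$ and index at most $p^{7c^3s}$.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be as in the statement, and put $L=\kk\otimes\bigoplus\gamma_k(\Gamma_1)/\gamma_{k+1}(\Gamma_1)$. Apply Lemma \ref{lem:cut} to the module $L$ with $t=1$ and $a=l-4$. It gives $S\subseteq L_1$ of codimension at most $7s$ with $S^{l-1}L_1=0$.

We descend to $\F_p$ by convexity, as in the theory of $G$-stable rank \cite{de}. Over a finite field of definition of $S$, consider the filtrations of $L_1$ with the following properties: the weights lie in $[-1,0]$ and sum to at least $-7s$, and $y_{l-1}\cdots y_1L_1=0$ whenever the filtration weights of the $y_i$ sum to more than $-1$. This set is compact and convex. It is nonempty, since we can give $S$ weight $0$ and a complement weight $-1$. By Lemma \ref{lem:fix} it has a member defined over $\F_p$. The part of weight greater than $-1/l$ is a subspace $S_0\subseteq\Gamma_1/\Phi(\Gamma_1)$ of codimension at most $7ls$ with $S_0^{l-1}L_1=0$.

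Let $\Gamma_2$ be generated by $W$ and the preimage of $S_0$. Consider a commutator of $l$ of these generators. If two entries lie in $W$, it is trivial. If exactly one does, it is a product of commutators starting with that entry. Hence $\gamma_l(\Gamma_2)\subseteq\gamma_l(\Gamma_1)^p$. Since $\gamma_l(\Gamma_1)$ has exponent at most $p^c$, the class drops after at most $c$ such steps. At most $c^2$ steps finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Choose $E\supseteq V$ as in Lemma \ref{lem:alp}, and a maximal abelian normal subgroup $A\supseteq E$, written additively. Then $C_P(A)=A$. Let $Q$ be the image of $P$ acting on $\Omega_1(A)\oplus A/pA$, a space of dimension at most $2r$. We first prove:
\begin{equation}\label{eq:star}
\parbox{0.8\textwidth}{every subgroup of $Q$ of length at most $c$ has a subgroup of length at most $8$ and index $p^{O_c(r)}$.}
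\end{equation}

In this argument ``bounded'' means bounded in terms of $c$, and ``bounded exponent'' means exponent $p^{O_c(1)}$. Let $N\subseteq P$ be the preimage of the given subgroup, and let $C=C_N(E\oplus A/pA)$. Each $\Omega_{k+1}(A)/\Omega_k(A)$ embeds in $\Omega_1(A)$, and each $p^kA/p^{k+1}A$ is a quotient of $A/pA$. So $N$ has length at most $c$ on all of these. In particular $N/C$ has class less than $2c$ and exponent dividing some $q=p^{O_c(1)}$. By Lemma \ref{lem:alp}, all subgroups of $C$ are generated by $r$ elements.

Put $c_0=2c+8$. If $y=(1+f)^q-1$, then $f\equiv\sum_{k=1}^{2c_0}\binom{1/q}ky^k$ modulo $f^{2c_0+1}$ in $\mathbb Q[f]$. So there are a bounded $b$ and polynomials $F,R$ over $\mathbb Z_{(p)}$ with
\begin{equation}\label{eq:root}
p^bf=F\big((1+f)^q\big)+f^{2c_0+1}R(f).
\end{equation}
Let $W=\Omega_{b+1}(A)\oplus A/p^{b+1}A$ and $\Gamma=W\rtimes N/C_N(W)$. This group has bounded class and exponent. For $W\subseteq\Gamma_1\subseteq\Gamma$ and $k\geq2c$, the group $\gamma_k(\Gamma_1)$ is an extension of a subgroup of $W$ by a section of $C$, so it is generated by $3r$ elements. By Lemma \ref{lem:class}, $N$ has a subgroup $N_1\supseteq A$ of index $p^{O_c(r)}$ with length at most $c_0$ on $W$.

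Let $g=1+f$ and $h=1+f'$ be elements of $X=N_1/A\subseteq\aut(A)$ with $g^q=h^q$. We claim that $\delta=f-f'$ satisfies $p^b\delta=0$. By \eqref{eq:root}, $p^b\delta$ is a combination of terms $f^i\delta f'^j$ with $i\geq c_0$ or $j\geq c_0$. Now $f^{c_0}$ kills $\Omega_{b+1}(A)$ and $f'^{c_0}A\subseteq p^{b+1}A$. If $\delta$ had additive order $p^k$ with $k>b$, then $p^{k-b-1}$ would kill every term and hence kill $p^b\delta$. This contradiction proves the claim.

Put $X_0=C_X(p^bA)$ and $C_1=(C\cap N_1)/A$. The $q$-th power map sends $X$ to $C_1$, and each fiber lies in a coset of $X_0$. Thus $|X|\leq|X_0||C_1|$, that is, $[X:X_0C_1]\leq|X_0\cap C_1|$. The group $X_0$ has length at most $cb+1$ on $A$ and centralizes $p^bA$, so it has bounded class and exponent. All subgroups of $C_1$ are generated by $r$ elements, so $|X_0\cap C_1|=p^{O_c(r)}$.

The preimage $N_0$ of $X_0$ has bounded class, and $N_0/Z(N_0)$ has bounded exponent. In a subgroup of class $l\geq9$, the terms $\gamma_k$ with $k\geq l-4$ are abelian and so are generated by $r$ elements. By Lemma \ref{lem:class}, $A$ lies in a subgroup of $N_0$ of class at most $8$ and index $p^{O_c(r)}$. This subgroup has length at most $8$ on $A$. Since $C$ maps trivially to $Q$, this proves \eqref{eq:star}.

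Now let $p^\nu$ be the largest order of a subgroup of $Q$ of length at most $8$, and put $T=\nm Q-\nu$. Take a $16$-optimal filtration for $Q$ and fix $0<\eta<1$. Applying \eqref{eq:star} to $Q_{\geq\eta}$ gives
\[D(16)\leq\nu+\eta T+O_\eta(r).\]
Also $D(8)\geq\nu$, so $u(16)\leq2(D(16)-D(8))\leq2\eta T+O_\eta(r)$. Lemma \ref{lem:D}(3) and Theorem \ref{thm:lin} give $\nm Q\leq D(16)+O(u(16)+r)$. Therefore $T\leq O(\eta T)+O_\eta(r)$. Taking $\eta$ to be a small absolute constant yields $T=O(r)$. As $V\subseteq\Omega_1(A)$, the theorem follows.
\end{proof}

\section{Finite groups}\label{sec:fin}
In this section we use the classification of finite simple groups and standard facts about them, for which see \cite{gls}. None of this is needed when $G$ is solvable.

\begin{lemma}\label{lem:cr}
If $X\subseteq GL_n(\F_p)$ is completely reducible and $d(X)\leq d$, then $|X|_p=p^{O(d^2n)}$.
\end{lemma}

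\begin{proof}
At most $3n/2$ composition factors of $X$ have order $p$ \cite{gglv}. Each nonabelian composition factor $T$ has a solvable subgroup $R_T$ whose conjugacy class is invariant under $\aut(T)$ and which satisfies $|T|_p\leq|R_T|_{p'}^{O(d^2)}$. For an alternating group take a Sylow $2$- or $3$-subgroup. For Lie type in characteristic $l\neq p$ take a Sylow $l$-subgroup. For Lie type in characteristic $p$ over a field with at least five elements take a Borel subgroup. In the remaining cases $|T|=2^{O(d^2)}$, and any nontrivial Sylow subgroup for a prime other than $p$ will do.

We claim that $X$ has a solvable subgroup of order divisible by $\prod|R_T|$. Let $N$ be a minimal normal subgroup, and choose such a subgroup $B$ of $X/N$ by induction. If $N$ is abelian, take the preimage of $B$. Otherwise let $R\subseteq N$ be the product of the corresponding $R_T$. The Frattini argument gives $X=N\cdot N_X(R)$. A minimal subgroup $B_1$ of $N_X(R)$ mapping onto $B$ meets $N$ inside $\Phi(B_1)$, so it is solvable. Take $B_1R$.

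A Hall $p'$-subgroup of this solvable group is completely reducible. By the theorem of P\'alfy and Wolf \cite{pa,wo}, a solvable completely reducible subgroup of $GL_n(\F_p)$ has order at most $p^{9n/4}$. The lemma follows.
\end{proof}

\begin{theorem}\label{thm:seq}
For every prime $p$, a finite group $G$ with $\rk(G)=r$ and $d(G)=d$ has a $p$-effective sequence of length $O(d^2r)$.
\end{theorem}

\begin{proof}
Only the ranks of $p$-subgroups will be used, and a $p$-effective sequence can be inflated from $G/O_{p'}(G)$. So assume $O_{p'}(G)=1$. Let $A$ be a maximal abelian normal subgroup; it is a $p$-group. Put $V=\Omega_1(A)$, $C=C_G(A)$ and $J=O_p(C)$. We bound the costs along the series
\[G\supseteq C_G(V)\supseteq C\supseteq C_C(J)\supseteq A\supseteq1\]
using Proposition \ref{prop:cost}. Each abelian section, such as $A/1$, costs at most $r$.

\emph{The section $X=G/C_G(V)$.} Let $R=O_p(X)$. The group $X/R$ acts faithfully on the sum of the composition factors of $V$, so it costs $O(d^2r)$ by Lemma \ref{lem:cr}. By Theorem \ref{thm:p}, applied to a Sylow $p$-subgroup of $G$, the group $R$ has a subgroup of index $p^{O(r)}$ and length at most $8$. Hence $D_R(8)\geq\nm R-O(r)$. Choose an $X$-invariant $8$-optimal filtration by Lemma \ref{lem:D}. Then $R_{\geq1/2}$ is normal in $X$, has index $p^{O(r)}$ in $R$, and has derived length at most $5$. So $R$ costs $O(r)$.

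\emph{The section $C_G(V)/C$.} Let $E=\{a\in A:\hat pa=0\}$. The group $C_G(V)/C_G(E)$ acts trivially on $V$ and $E/V$, so it is abelian. Let $1+f$ be an automorphism of $A$ with $fE=0$ and $(1+f)^p=1$. Suppose that $fa$ has order $p^k$ with $k\geq2$. In the relation $\sum_{i\geq1}\binom pif^ia=0$, the first term has order $p^{k-1}$ and all the others have smaller order, which is impossible. So $fA\subseteq V$. The product of any two such maps $f$ is therefore zero, and Proposition \ref{prop:cost}(2) applies to $C_G(E)/C$. The total cost is at most $2r$.

\emph{The section $C/C_C(J)$.} Every abelian subgroup of $J$ that is normal in $G$ lies in $A=Z(J)$. It follows that $J$ has class at most $2$, since otherwise its next-to-last nontrivial lower central term would be abelian and noncentral. Also $\bar J=J/A$ is elementary abelian: if it had exponent $p^e$ with $e\geq2$, the $p^{e-1}$-th powers in $J$ would commute.

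Commutation is a $C$-invariant alternating pairing $\bar J\times\bar J\to V$, where $C$ acts trivially on $V$. Totally isotropic subspaces lift to abelian subgroups. So they have dimension at most $r$, and no nonzero one is $G$-invariant. If $\bar J$ were not a semisimple $C$-module, the last nonzero term of its radical series would be totally isotropic and $G$-invariant. Thus $\bar J$ is semisimple.

Consider the simple submodules of $\bar J$ that have dimension at least $2$ over their endomorphism field. Choose representatives $W_i$ for them up to isomorphism and duality. The $W_i$ are mutually orthogonal. The components of the pairing on $W_i$ are traces of multiples of a single alternating or Hermitian form over the endomorphism field. So $W_i$ has a totally isotropic subspace of at least a third of its dimension, and $\sum\dim W_i\leq3r$.

The kernel $C_1$ of $C$ on $\bigoplus W_i$ does not depend on the choices, so it is normal in $G$. By Lemma \ref{lem:cr}, $C/C_1$ costs $O(d^2r)$. The sections $C_1/C_C(\bar J)$ and $C_C(\bar J)/C_C(J)$ are abelian.

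\emph{The section $C_C(J)/A$.} Let $T_1,\dots,T_k$ be the simple quotients of the components of $C$. The generalized Fitting subgroup of $C$ is the product of $J$ and the components, and its centralizer in $C$ is $A$. Hence
\[\textstyle\prod T_j\subseteq C_C(J)/A\subseteq\aut(\prod T_j).\]
Let $r_j$ be the largest rank of the image in $T_j$ of an abelian $p$-subgroup of the $j$-th component. The components commute and have simple quotients of order divisible by $p$, so $k\leq\sum r_j\leq r$. Outer automorphism groups of simple groups have derived length at most $3$, and $(k!)_p\leq p^k$. So the part above $\prod T_j$ costs $O(r)$.

If $T_j$ is sporadic (including the Tits group), alternating, or of Lie type in characteristic $p$, then $|T_j|_p=p^{O(d^2r_j)}$. To see this we may ignore finitely many groups. For alternating groups use disjoint $p$-cycles, or disjoint double transpositions when $p=2$; their lifts commute. For Lie type the Schur multiplier then has order prime to $p$, and we use the center of a root subgroup. So the product of these factors costs $O(d^2r)$.

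Each remaining $T_j$ is of Lie type in a characteristic other than $p$. Let $M_j$ be the Lie algebra of the adjoint algebraic group, plus its twist by the exceptional graph automorphism when there is one. Then $M_j$ is a faithful module of dimension $O(d^2)$, and the function $H\mapsto\dim M_j^H$ is invariant under $\aut(T_j)$. Make the same choice for isomorphic factors. Let $\theta$ be the sum of the Brauer characters of the $M_j$, averaged over $G$. For a $p$-subgroup $H$ of the product of these factors, $[\theta|_H,1_H]=\sum\dim M_j^H$. By Proposition \ref{prop:cost}(3), this product costs at most $\theta(1)=O(d^2r)$.
\end{proof}

Theorems \ref{thm:seq} and \ref{thm:top} together prove Theorem \ref{thm:main}.

\begin{remark}\label{rem:gap}
We do not know whether $\mathrm h(G)=O(\rk(G))$ for all finite groups. The case we cannot handle is that of projective classical groups of large dimension in characteristic other than $p$, such as $PSL_n(\F_q)$ with $p$ dividing $n$ and a high power of $p$ dividing $q-1$. There the natural module is not a module for the group, and the adjoint module used above gives a bound of order $n^2$ at the prime $p$.
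\end{remark}

\end{document}
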